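\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\newtheorem{ex}[lem]{Example}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\SG}{\Sp_{\G}(k)}
\newcommand{\SGc}{\Sp_{\G}(k)_{\geq 1}}
\newcommand{\RR}{\mathrm{Shv}_{\bullet}(\Sper k)_{\geq 1}}
\newcommand{\Sm}{\mathrm{Sm}/k}
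\newcommand{\KMW}{\mathbf K^{MW}}
\newcommand{\nis}{\mathsf{nis}}

\begin{document}

\title{Infinite $\mathbb G_m$-loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a recognition principle for infinite motivic loop spaces that assumes no addition, no transfers and no simplicial deloopings. Over a perfect field in which $-1$ is a sum of squares, inverting $\G_m$ alone on pointed connected motivic spaces produces the $\infty$-category of $1$-connective motivic spectra. In particular, every connected infinite $\G_m$-loop space is an infinite $\PP^1$-loop space. This fails over every formally real field, and there we identify the resulting category: its objects are motivic spectra together with a desuspension of their real \'etale realization. We also prove a finite form of the principle. Over a non-real field of characteristic zero, a connected motivic space with finitely many nonzero homotopy sheaves is an infinite $\PP^1$-loop space as soon as it has an explicit finite number of $\G_m$-deloopings.
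\end{abstract}

\maketitle

\section{Introduction}

In topology an infinite loop space is recognized by a coherently commutative addition, which can be recorded in one of Segal's $\Gamma$-spaces \cite{Seg}. Voevodsky asked for a counterpart in motivic homotopy theory, where the circle is replaced by $\PP^1\simeq S^1\wedge\G_m$ \cite[\S8]{Voe}. The answers given in \cite{GP}, \cite{EHKSY} and \cite{GPO} rest on his framed correspondences. In the framed motivic $\Gamma$-spaces of Garkusha, Panin and {\O}stv{\ae}r \cite{GPO}, each factor of $\PP^1$ has its own variable. A Segal condition on finite sets supplies the $S^1$-deloopings, and a cancellation axiom on smooth schemes supplies the $\G_m$-deloopings.

One would expect these two directions to be independent. The Tate circle $\G=(\G_m,1)$ is a sheaf of sets. It has no pinch map, and a $\G$-loop space carries no evident multiplication. We show that they are not independent. For connected spaces the $\G$-deloopings produce and determine the $S^1$-deloopings, and the orderings of the base field are the only obstruction.

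We work over a perfect field $k$ and use the language of $\infty$-categories.

\begin{dfn}
A {\it $\G$-spectrum\/} is a sequence of pointed motivic spaces $X_0,X_1,\dots$ with equivalences $X_n\simeq\Omega_{\G}X_{n+1}$. Its term $X_0$ is an {\it infinite $\G$-loop space}. We write $\SG$ for the $\infty$-category of $\G$-spectra, and $\SGc$ for the full subcategory on which every $X_n$ is connected.
\end{dfn}

Forgetting the simplicial deloopings of a motivic spectrum defines a functor
\begin{equation}\label{eq:forget}
\Omega^\infty_{S^1}\colon\SH(k)_{\geq1}\longrightarrow\SGc,\qquad
E\longmapsto\bigl(\Omega^\infty_{\PP^1}(\G^{n}\wedge E)\bigr)_{n\geq0}.
\end{equation}
Here $\G^n$ is the $n$th smash power, and $\SH(k)_{\geq1}$ refers to the homotopy $t$-structure. For a pointed motivic space $A$ we put
$$
Q_{\G}A=\colim_n\Omega^n_{\G}(\G^n\wedge A),\qquad
QA=\Omega^\infty_{\PP^1}\Sigma^\infty_{\PP^1}A .
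$$

\begin{thm}\label{thm:first}
For a perfect field $k$ the following are equivalent.
\begin{enumerate}
\item The field $k$ is non-real, that is, $-1$ is a sum of squares in $k$.
\item The functor \eqref{eq:forget} is an equivalence of $\infty$-categories.
\item The map $Q_{\G}A\to QA$ is an equivalence for every pointed connected motivic space $A$.
\item Every connected infinite $\G$-loop space is an infinite $\PP^1$-loop space.
\end{enumerate}
\end{thm}

Condition (1) holds for algebraically closed fields, $p$-adic fields, totally imaginary number fields and all fields of positive characteristic. For such $k$ the $\Gamma$-space structure and the framed transfers on a connected infinite loop space are consequences of its $\G$-deloopings. Moreover, the motivic stable stems can be computed with a single simplicial suspension:
$$
\pi_{i+j,j}(\mathbf 1)\cong\colim_n\,[S^{i+1}\wedge\G^{n+j},\,S^1\wedge\G^{n}],\qquad i\geq0,\ j\in\mathbb Z .
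$$
That one suspension is needed. Each $\G^n$ is a discrete motivic space, so $Q_{\G}S^0$ is discrete, while $QS^0$ is not.

Our second theorem describes $\SGc$ over every perfect field. Let $\Sper k$ be the profinite space of orderings of $k$, and let $\rho\colon S^0\to\G$ be the point $-1$. Inverting $\rho$ gives real \'etale realization functors $R$ with values in sheaves on $\Sper k$; see \S\ref{sec:proofs}.

\begin{thm}\label{thm:second}
For every perfect field $k$ there is a cartesian square of $\infty$-categories
$$
\xymatrix{
\SGc\ar[r]^-{\Sigma^\infty_{S^1}}\ar[d]_R&\SH(k)_{\geq1}\ar[d]^R\\
\RR\ar[r]^-{\Sigma^\infty}&\Sp(\Sper k)_{\geq1}.}
$$
For a pointed connected motivic space $A$, with real \'etale localization $A_r$, there is a natural equivalence
$$
Q_{\G}A\simeq QA\times_{\Omega^\infty\Sigma^\infty A_r}A_r .
$$
\end{thm}

For $k=\mathbb R$ the right vertical functor is real realization \cite{Bac18}. A connected $\G$-spectrum over $\mathbb R$ is thus a motivic spectrum $E\in\SH(\mathbb R)_{\geq1}$, a pointed connected space $Y$, and an equivalence between $\Sigma^\infty Y$ and the real realization of $E$.

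Finally we show that finitely many deloopings suffice for truncated spaces. Recall that the {\it level\/} of a non-real field is the least $s$ such that $-1$ is a sum of $s$ squares.

\begin{thm}\label{thm:third}
Let $k$ be a non-real perfect field of level $s$, let $t\geq1$, and put $n=3(s+1)t^2$. Let $A$ be a pointed connected motivic space with $\pi_iA=0$ for $i>t$.
\begin{enumerate}
\item If $A$ is an $n$-fold $\G$-loop space, then it is the infinite loop space of a motivic $S^1$-spectrum.
\item If $k$ has characteristic zero, then $A$ is an infinite $\PP^1$-loop space if and only if it is an $(n+t+1)$-fold $\G$-loop space.
\end{enumerate}
\end{thm}

We do not claim that these bounds are optimal. The restriction on the characteristic in (2) comes only from our use of the $\PP^1$-Freudenthal theorem of \cite{ABH}.

All three theorems come from the relation $[u][u]=[-1][u]$ in Milnor--Witt $K$-theory. It says that after one suspension the diagonal of $\G$ is multiplication by $\rho$. The difference between a wedge and a product is quadratic, so $\G$ acts on it through its diagonal. Hence $\G$-stabilization inverts $\rho$ on this difference, and kills it when $\rho$ is nilpotent.

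\subsection*{Guide to the paper.}
In \S\ref{sec:diagonal} we list the results of Morel that we use, and we study the diagonal of $\G$. Theorems \ref{thm:first} and \ref{thm:second} are proved in \S\ref{sec:proofs}. Theorem \ref{thm:third} and some further consequences are proved in \S\ref{sec:further}.

\subsection*{Notation.}
The following symbols keep their meaning throughout.
\medskip

\begin{tabular}{l|l}
$k$, $\Sm$ & perfect field, smooth separated $k$-schemes of finite type\\
$s$, $N$ & level of $k$ and $N=s+1$, when $k$ is non-real\\
$\M$, $L$ & pointed motivic spaces, motivic localization\\
$\Sigma$, $\Omega$, $\Omega_{\G}$ & simplicial suspension, simplicial loops, $\G$-loops\\
$\pi_i$, $\tau_{\leq t}$ & Nisnevich homotopy sheaves and truncations\\
$[-,-]$ & pointed homotopy classes of maps in $\M$\\
$\mathbf G_{-1}$ & contraction $U\mapsto\ker(1^*\colon\mathbf G(U\times\G_m)\to\mathbf G(U))$\\
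$\RR$ & pointed connected sheaves of spaces on $\Sper k$\\
$\Sp(\Sper k)_{\geq1}$ & $1$-connective sheaves of spectra on $\Sper k$
\end{tabular}

\subsection*{Relations to other works.}
The recognition principles of \cite{EHKSY} and \cite{GPO} construct deloopings from an addition and framed transfers. Theorem \ref{thm:first} goes in the other direction, and framed correspondences play no role in its proof. Stabilization with respect to $\G$ has mostly been studied for $S^1$-spectra. Bachmann--Yakerson \cite{BY} and Bachmann \cite{Bac23} show that high contractions of strictly $\A^1$-invariant sheaves extend to homotopy modules. This covers Eilenberg--Mac\,Lane spaces of such contractions in Theorem \ref{thm:third}. Asok, Bachmann and Hopkins \cite{ABH} compare a simply connected space with its $\PP^1$-stabilization. Their theorem gives isomorphisms of homotopy sheaves in a range that grows with the simplicial connectivity, whereas here the simplicial connectivity stays fixed.

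The closest earlier result is the theorem of Asok, Bachmann, Elmanto and Hopkins \cite{ABEH}, which computes the effect of inverting the map $\rho$ on connected motivic spaces. We compute the effect of inverting the object $\G$. Their theorem is an input to our treatment of real fields. The centrality of $\rho$ after a suspension is also used in their work, and their theorem implies Lemma \ref{lem:nilpotent} without the explicit exponent.

The idea that a null diagonal kills quadratic functors under stabilization is due to Goodwillie \cite[\S3]{Goo}. We also use Segal's delooping argument \cite{Seg} and Ganea's construction \cite{Gan}. That such constructions need only universal colimits, and so apply to motivic spaces, is exploited in \cite{DH}. Theorem \ref{thm:second} is suggested by the analogy between $\G$ and the sign circle of $C_2$-equivariant topology; see \cite{RS} and \cite{Hil} for the corresponding loop spaces.

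\section{$\G$-spectra and the diagonal of $\G$}\label{sec:diagonal}

A {\it sheaf\/} is a Nisnevich sheaf of spaces on $\Sm$, and a motivic space is an $\A^1$-invariant sheaf. Connectivity always refers to homotopy sheaves. Wedges, smash products and suspensions of motivic spaces are formed in $\M$. By contrast, $|-|$ denotes geometric realization in sheaves.

We use the following results. The first is standard; see \cite[Proposition 3.15]{Hoy}. The others are due to Morel \cite{Mor}; see also \cite[\S2.1]{ABH}.
\begin{enumerate}
\item[(M1)] Limits and filtered colimits of motivic spaces are computed sectionwise. The functor $L$ preserves finite products, and pushouts of motivic spaces are stable under base change.
\item[(M2)] A pointed connected sheaf is a motivic space if and only if its homotopy sheaves are strongly $\A^1$-invariant. An abelian strongly $\A^1$-invariant sheaf is strictly $\A^1$-invariant. The component of the base point of a pointed motivic space is a motivic space \cite[5.46, 6.1--6.3]{Mor}.
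\item[(M3)] The functor $L$ preserves $j$-connected sheaves. If $Y$ is a pointed simply connected sheaf, then $L\Omega Y\simeq\Omega LY$ \cite[6.38, 6.46]{Mor}.
\item[(M4)] If $Y\in\M$ is connected, then $\Omega_{\G}Y$ is connected and $\pi_i\Omega_{\G}Y=(\pi_iY)_{-1}$. Contraction is exact on strongly $\A^1$-invariant sheaves \cite[6.13, 7.33]{Mor}.
\item[(M5)] We have $\pi_1(\Sigma\G^2)=\KMW_2$. This sheaf is unramified, and the canonical map $\G^2\to\pi_1(\Sigma\G^2)$ is $(a,b)\mapsto[a][b]$ \cite[3.37, 7.13]{Mor}.
\end{enumerate}
We also need two facts about sheaves, both of which can be checked on stalks.
\begin{enumerate}
\item[(S1)] A map of sheaves over a pointed connected sheaf is an equivalence if and only if it is an equivalence on the fibers over the base point.
\item[(S2)] Geometric realization preserves a fiber sequence of simplicial pointed sheaves whose total space and base are degreewise connected \cite[Theorem B.4]{BF}.
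\end{enumerate}

\begin{dfn}
A {\it sequence\/} is a family of objects $X_n\in\M$ with structure maps $\sigma\colon\G\wedge X_n\to X_{n+1}$. It is a {\it prespectrum\/} if it is indexed by the integers $n\geq0$, and a {\it tower\/} if it is indexed by the integers $n\leq0$.
\end{dfn}

Since $\G\wedge-$ has a right adjoint, limits and colimits of sequences are formed levelwise. Since $\Omega_{\G}$ preserves filtered colimits, the inclusion of $\SG$ into prespectra has a left adjoint $\lambda$ with
$$
(\lambda X)_n=\colim_m\Omega_{\G}^mX_{n+m};
$$
see \cite[\S4]{Hov}. The functor $\lambda$ preserves finite limits. By (M4) it also preserves levelwise $j$-connected objects. Thus $\SGc$ is closed under colimits in $\SG$. For $X\in\SGc$ the suspension $\Sigma^jX$, formed in $\SG$, is levelwise $j$-connected by (M3).

We regard $\SH(k)$ as the category of $(S^1,\G)$-bispectra, that is, of spectrum objects in $\SG$. This gives an adjunction $(\Sigma^\infty_{S^1},\Omega^\infty_{S^1})$ with
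\begin{equation}\label{eq:Q}
\Omega^\infty_{S^1}\Sigma^\infty_{S^1}X=\colim_j\Omega^j\Sigma^jX .
\end{equation}
By the connectivity of $\Sigma^jX$, it restricts to an adjunction between $\SGc$ and $\SH(k)_{\geq1}$. The right adjoint is \eqref{eq:forget}. It is conservative, since it detects all homotopy sheaves of a $1$-connective spectrum.

The {\it join\/} $A*A'$ of two sequences is the pushout of the projections $A\leftarrow A\times A'\to A'$. Let $\Delta\colon\G\to\G\wedge\G$ be the diagonal.

\begin{lem}\label{lem:join}
\begin{enumerate}
\item The join $F=A*A'$ has terms $F_n\simeq\Sigma(A_n\wedge A'_n)$. Its structure maps are the composites
$$
\G\wedge F_n\xrightarrow{\ \Delta\wedge1\ }\G\wedge\G\wedge F_n\xrightarrow{\ \theta\ }F_{n+1},
$$
where $\theta$ lets the first copy of $\G$ act on $A$ and the second on $A'$.
\item Let $E\to B\leftarrow E'$ be maps of sequences with fibers $A$ and $A'$. Then the fiber of $E\sqcup_{E\times_BE'}E'\to B$ is $A*A'$.
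\end{enumerate}
\end{lem}

\begin{proof}
(1) The pushout of $A\leftarrow A\vee A'\to A'$ is contractible. Collapsing it identifies $A*A'$ with the levelwise suspension of the cofiber of $A\vee A'\to A\times A'$. Represent $A$ and $A'$ by pointed simplicial presheaves with strict structure maps. By (M1), the strict product and its strict quotient by the wedge represent $A\times A'$ and this cofiber. On both, the structure map is $(g,a,a')\mapsto(\sigma(g,a),\sigma(g,a'))$.

(2) Pull the pushout back along $\ast\to B$. The span becomes $A\leftarrow A\times A'\to A'$, and the square remains a pushout in each level by (M1).
\end{proof}

\begin{ex}\label{ex:joins}
Part (2) gives three fiber sequences of sequences:
\begin{gather*}
\Omega X*\Omega Y\to X\vee Y\to X\times Y,\qquad
\Omega B*\Omega B\to\Sigma\Omega B\to B,\\
F*\Omega B\to E/F\to B .
\end{gather*}
In the last one, $F$ is the fiber of a map $E\to B$ and $E/F$ is the cofiber of $F\to E$. All constructions here are levelwise.
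\end{ex}

Recall that Milnor--Witt $K$-theory has a central generator $\eta$ and satisfies
\begin{gather*}
[ab]=[a]+[b]+\eta[a][b],\qquad [1]=0,\qquad [a][1-a]=0\quad(a\neq1),\\
[a][-a]=0,\qquad[a][a]=[-1][a]=[a][-1];
\end{gather*}
see \cite[3.1, 3.5, 3.7]{Mor}.

\begin{lem}\label{lem:diagonal}
The maps $\Delta$, $\rho\wedge1$ and $1\wedge\rho$ from $\G$ to $\G\wedge\G$ become homotopic after one simplicial suspension.
\end{lem}

\begin{proof}
Evaluation at $\Spec k$ is a stalk for the Nisnevich topology. Hence (M4) and (M5) give
$$
[\Sigma\G,\Sigma\G^2]=(\KMW_2)_{-1}(k)\subset K^{MW}_2(k(u)).
$$
The three maps correspond to $[u][u]$, $[-1][u]$ and $[u][-1]$, which are equal.
\end{proof}

The next proof changes only two coordinates at a time. It therefore does not require $\pi_1(\Sigma\G^N)$ to be abelian.

\begin{lem}\label{lem:nilpotent}
If $k$ is non-real, then $\Sigma\rho^{\wedge N}\colon S^1\to\Sigma\G^N$ is null.
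\end{lem}

\begin{proof}
Units $a_1,\dots,a_N\in k^\times$ define a class $\langle a_1,\dots,a_N\rangle\in[S^1,\Sigma\G^N]$, which is trivial if some $a_i$ equals $1$. Up to a permutation of the factors, it is the smash product of $\langle a_i,a_j\rangle\colon S^1\to\Sigma\G^2$ with the remaining points. By (M5) we may therefore replace two entries $a_i,a_j$ by $b_i,b_j$ whenever $[a_i][a_j]=[b_i][b_j]$.

The formula for the symbol of a product shows that $[a][cb]=[a][b]$ if $[a][c]=0$, and that $[ac][b]=[a][b]$ if $[c][b]=0$. We have
$$
[-1][x^2]=(2[-1]+\eta[-1][-1])[x]=[1][x]=0,
$$
and so
\begin{equation}\label{eq:square}
[-1][-1]=[-1][-x^2].
\end{equation}
If $a+b\neq0$ and $c=-b/a$, then
\begin{equation}\label{eq:sum}
[a][b]=[a][(-a)c]=[a][c]=[a(1-c)][c]=[a+b][c].
\end{equation}

Write $-1=x_1^2+\dots+x_s^2$. Since $s$ is minimal, no $x_i$ and no partial sum vanishes. By \eqref{eq:square},
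$$
\langle-1,\dots,-1\rangle=\langle-1,-x_1^2,\dots,-x_s^2\rangle .
$$
Now apply \eqref{eq:sum} to the second entry and each later entry in turn. The second entry becomes $-x_1^2-\dots-x_s^2=1$.
\end{proof}

We call $Y\in\M$ {\it periodic\/} if $\rho^*\colon\Omega_{\G}Y\to Y$ is an equivalence. A $\G$-spectrum $X$ is {\it periodic\/} if all its terms are. Equivalently, all the maps
$$
r=\sigma\circ(\rho\wedge1)\colon X_n\longrightarrow X_{n+1}
$$
are equivalences.

\begin{prop}\label{prop:key}
Let $F=A*A'$ be a join of sequences.
\begin{enumerate}
\item If $k$ is non-real, then every $N$-fold structure map $\G^N\wedge F_n\to F_{n+N}$ is null.
\item If $F$ is a prespectrum, then $\lambda F$ is periodic. This holds for every perfect $k$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By Lemma \ref{lem:join}, the map factors through $\Delta^{\wedge N}\wedge1_{F_n}$, and $F_n$ is a suspension. Lemma \ref{lem:diagonal} lets us replace the factors $\Delta$ by $\rho\wedge1$, one at a time. Up to a permutation the result is $\rho^{\wedge N}\wedge1_{\G^N\wedge F_n}$, which is null by Lemma \ref{lem:nilpotent}.

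(2) The space $Y=(\lambda F)_n$ is connected, and so is $\Omega_{\G}Y$. It suffices to show that the homomorphism
$$
\rho^*\colon[\G\wedge K,Y]\longrightarrow[K,Y]
$$
is bijective for $K=S^i\wedge U_+$, where $i\geq1$ and $U\in\Sm$. We have $[K,Y]=\colim_m[\G^m\wedge K,F_{n+m}]$, and likewise for $\G\wedge K$. Put $K'=\G^m\wedge K$ and $j=n+m$. Since $K'$ is a suspension, Lemma \ref{lem:diagonal} applies after smashing with $K'$. We describe maps by formulas, in which $g$ is the new coordinate of the colimit and $u$ is the coordinate on which $\rho^*$ acts.

Let $f\colon K'\to F_j$ represent an element of $[K,Y]$. The map $(g,u,x)\mapsto\theta(g,u,f(x))$ represents an element of $[\G\wedge K,Y]$. Its image under $\rho^*$ is
$$
\theta(g,-1,f(x))\simeq\theta(g,g,f(x))=\sigma(g,f(x)),
$$
which represents the same element as $f$. So $\rho^*$ is surjective.

Let $f\colon\G\wedge K'\to F_j$ represent an element of the kernel. After increasing $m$, we may assume that $x\mapsto f(-1,x)$ is null. The next representative of the same element is
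$$
\theta(g,g,f(u,x))\simeq\theta(g,-1,f(u,x))\simeq\theta(g,u,f(-1,x)),
$$
and the last map is null. So $\rho^*$ is injective.
\end{proof}

\section{Infinite $\G$-loop spaces and infinite motivic loop spaces}\label{sec:proofs}

We shall construct simplicial deloopings in sheaves. The following lemma shows that they need no further localization.

\begin{lem}\label{lem:deloop}
Let $B_n$, $n\geq0$, be pointed connected sheaves with maps $B_n\to\Omega_{\G}B_{n+1}$. If the sheaves $\Omega B_n$ form an object of $\SGc$, then so do the $B_n$.
\end{lem}

\begin{proof}
The homotopy sheaves of $B_n$ are those of $\Omega B_n$, shifted by one. So $B_n$ is a motivic space by (M2). By (M4), $B_n\to\Omega_{\G}B_{n+1}$ is a map of connected sheaves. It is an equivalence after applying $\Omega$, and hence an equivalence.
\end{proof}

For $X\in\SGc$ let $W_\bullet=S^1_\bullet\wedge X$ be the simplicial object of $\SGc$ defined by the simplicial circle. Thus $W_m$ is the coproduct of $m$ copies of $X$ in $\SGc$, and the colimit of $W_\bullet$ is $\Sigma X$. We write $|W|$ for the levelwise realization in sheaves. If $|W|$ lies in $\SGc$, then $|W|=\Sigma X$, and Segal's map $X=W_1\to\Omega|W|$ is the unit $X\to\Omega\Sigma X$.

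For real fields we need the main theorem of \cite{ABEH}, which we state over $k$.

\begin{thm}[{\cite[Theorem 1.1]{ABEH}}]\label{thm:ABEH}
Pullback from the small real \'etale site identifies sheaves of spaces on $\Sper k$ with the motivic spaces that satisfy real \'etale descent. Every pointed such space is periodic. If $A\in\M$ is connected, then
$$
A_r=\colim\bigl(A\xrightarrow{\rho}\G\wedge A\xrightarrow{\rho}\G^2\wedge A\to\cdots\bigr)
$$
is the initial motivic space under $A$ that satisfies real \'etale descent.
\end{thm}

\begin{lem}\label{lem:real}
\begin{enumerate}
\item Theorem \ref{thm:ABEH} identifies $\RR$ with the category of connected periodic motivic spaces.
\item If $Y_\bullet$ is a simplicial object of this category, then the sheaf $|Y_\bullet|$ also belongs to it.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $Y$ is connected and periodic, then its identity map extends over the telescope $Y_r$. So $Y$ is a retract of $Y_r$ and satisfies real \'etale descent. It is connected for this finer topology as well.

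Conversely, let $Y$ come from a pointed connected sheaf on $\Sper k$, and let $Y^\circ\subset Y$ be the Nisnevich component of the base point. The real \'etale sheafification of $Y^\circ$ is a pointed subobject of the real \'etale connected sheaf $Y$, so it equals $Y$. Hence $Y\simeq(Y^\circ)_r$, and this telescope is connected.

(2) Let $\mathcal A$ be the category of sheaves of groups on $\Sper k$, viewed as Nisnevich sheaves. Apply (1) and (M4) to classifying spaces. This shows that $\mathcal A$ consists exactly of the strongly $\A^1$-invariant sheaves $\mathbf G$ for which $\rho^*\colon\mathbf G_{-1}\to\mathbf G$ is bijective. In particular $\pi_qY_m\in\mathcal A$.

The inclusion of $\mathcal A$ into Nisnevich sheaves of groups is full and preserves finite limits. It also preserves epimorphisms. Indeed, an epimorphism in $\mathcal A$ induces a map of classifying spaces whose fiber is connected on $\Sper k$, and hence connected by (1). So $\mathcal A$ is closed under Nisnevich kernels, images and quotients by normal subobjects.

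Now sheafify the first quadrant spectral sequence of \cite[Theorem B.5]{BF}:
$$
E^2_{p,q}=\pi_p(\pi_qY_\bullet)\Longrightarrow\pi_{p+q}|Y_\bullet|,\qquad q\geq1 .
$$
All its terms lie in $\mathcal A$. Thus $\pi_1|Y_\bullet|\in\mathcal A$, and each higher homotopy sheaf is a finite iterated extension of abelian members of $\mathcal A$. Such an extension is strictly $\A^1$-invariant, and $\rho^*$ is bijective on it because contraction is exact. By (M2) and (M4), $|Y_\bullet|$ is a periodic motivic space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first}]
Assume (1), and let $X,Y\in\SGc$. Their coproduct is $\lambda(X\vee Y)$. By Example \ref{ex:joins}, the fiber of $\lambda(X\vee Y)\to X\times Y$ is $\lambda(\Omega X*\Omega Y)$. This is contractible by Proposition \ref{prop:key}(1). By (S1), finite coproducts in $\SGc$ are products.

It follows that $W_m\simeq X^{\times m}$. So in each level $W_\bullet$ satisfies Segal's condition and has connected terms. By \cite[Proposition 1.5]{Seg}, applied to stalks, $X\to\Omega|W|$ is an equivalence. Lemma \ref{lem:deloop} shows that $|W|=\Sigma X$. Thus $X\to\Omega\Sigma X$ is an equivalence for every $X\in\SGc$. By \eqref{eq:Q}, $\Sigma^\infty_{S^1}$ is fully faithful on $\SGc$. Its right adjoint is conservative, which proves (2).

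Assume (2). The free $\G$-spectrum on a connected space $A$ is $X=\lambda(\G^\bullet\wedge A)$. The map $Q_{\G}A\to QA$ is the zeroth level of the unit $X\to\Omega^\infty_{S^1}\Sigma^\infty_{S^1}X$, which gives (3). For any $\G$-spectrum, the components of the base points form an object of $\SGc$ by (M2) and (M4). This gives (4).

A connected infinite $\G$-loop space $A$ is a retract of $Q_{\G}A$. So each of (3) and (4) implies that $\pi_1A$ is abelian. Suppose that $k$ is real, so that $\Sper k$ is nonempty. Let $A$ correspond to the constant sheaf on $\Sper k$ given by the classifying space of a nonabelian finite group. By Lemma \ref{lem:real} it is connected and periodic, and hence an infinite $\G$-loop space. Its fundamental sheaf is nonabelian, so (3) and (4) both fail.
\end{proof}

We turn to Theorem \ref{thm:second}. For a connected periodic space $Y$, let $cY\in\SGc$ be the constant sequence $Y,Y,\dots$ with structure equivalences $(\rho^*)^{-1}$. For $X\in\SGc$ put
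$$
RX=\colim\bigl(X_0\xrightarrow{r}X_1\xrightarrow{r}\cdots\bigr).
$$
The functor $R$ preserves filtered colimits, and it preserves those levelwise finite limits that stay in $\SGc$.

\begin{lem}\label{lem:R}
The space $RX$ is connected and periodic. The functor $R$ is left adjoint to $c$, and $Rc\simeq\mathrm{id}$. Put $DX=\fib(X\to cRX)\in\SG$. For a map $f\colon X\to X'$ in $\SGc$ the following are equivalent:
\begin{enumerate}
\item[(a)] the fiber of $f$ is periodic;
\item[(b)] the map $X\to X'\times_{cRX'}cRX$ is an equivalence;
\item[(c)] the map $Df$ is an equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K=S^i\wedge U_+$ with $i\geq1$. For $h\colon K\to X_n$, the map $rh$ is the restriction of $\sigma(u,h(x))$ to $u=-1$. For $h\colon\G\wedge K\to X_n$, Lemma \ref{lem:diagonal} gives
$$
rh(u,x)=\sigma(-1,h(u,x))\simeq\sigma(u,h(-1,x)).
$$
So $\rho^*\colon[\G\wedge K,RX]\to[K,RX]$ is surjective and has trivial kernel. Since $RX$ is connected, it is periodic.

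If $Y$ is periodic, then $\rho$ induces equivalences $\Map(\G\wedge X_n,Y)\simeq\Map(X_n,Y)$. Hence
$$
\Map(X,cY)\simeq\lim_n\Map(X_n,Y)\simeq\Map(RX,Y).
$$
On $cY$ the maps $r$ are identities, so $RcY\simeq Y$.

Let $F$ be the fiber of $f$. In level $n$ the map in (b) lies over the connected sheaf $X'_n$, and on fibers it is $F_n\to\colim_mF_m$. These maps are equivalences for all $n$ exactly when $F$ is periodic. The map in (b) also lies over the connected sheaf $RX$, and on those fibers it is $(Df)_n$. Both equivalences now follow from (S1).
\end{proof}

\begin{prop}\label{prop:unit}
For every $X\in\SGc$ the functor $D$ inverts the unit $X\to\Omega\Sigma X$.
\end{prop}

\begin{proof}
By Example \ref{ex:joins} and Proposition \ref{prop:key}(2), the map from a binary coproduct to the product in $\SGc$ has periodic fiber. Lemma \ref{lem:R} therefore gives $DW_m\simeq(DX)^{\times m}$.

Let $P_\bullet\to W_\bullet$ be the simplicial path object. Thus $P_m=W_{m+1}$, the map $P_m\to W_m$ collapses one summand, and $|P|\simeq\ast$. Let $T_\bullet$ be the fiber of this map. Each $P_m\to W_m$ has a section, so $T_m\in\SGc$. By (S2) we have $|T|\simeq\Omega|W|$, and $X=T_0\to|T|$ is Segal's map.

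The degeneracy $P_0\to P_m$ is the inclusion of the collapsed summand. Hence $DT_0\to DT_m$ is the inclusion of $DX$ as the fiber of a projection $(DX)^{\times(m+1)}\to(DX)^{\times m}$, which is an equivalence. So $DT_\bullet$ is constant with value $DX$.

By Lemma \ref{lem:real}, $Y=|RT_\bullet|$ is a connected periodic motivic space. The structure maps of $|cRT_\bullet|$ are sections of $\rho^*$, so $|cRT_\bullet|\simeq cY$. Now (S2) yields a fiber sequence
$$
DX\longrightarrow|T|\longrightarrow cY .
$$

We claim that $|T|\in\SGc$. Its terms are connected. To see that they are $\A^1$-invariant, note that any map $U\times\A^1\to Y$ comes from a map $y\colon U\to Y$. We must compare the lifts of $y$ to $|T|_n$ over $U$ and over $U\times\A^1$. This is a Nisnevich local question on $U$, so we may assume that $y$ is the base point. The two spaces of lifts are then $(DX)_n(U)$ and $(DX)_n(U\times\A^1)$, and these agree. Next, $|T|_n\to\Omega_{\G}|T|_{n+1}$ lies over the equivalence $Y\to\Omega_{\G}Y$, and on fibers it is a structure equivalence of $DX$. It is an equivalence by (S1). This proves the claim.

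By Lemma \ref{lem:deloop} we get $|W|=\Sigma X$, and $X\to|T|$ is the unit. This map induces an equivalence from the fiber of $X\to cRX$ to the fiber of $|T|\to cY$. By (S1) it is the base change of $cRX\to cY$. Its fiber is therefore periodic, and Lemma \ref{lem:R} applies.
\end{proof}

For $E\in\SH(k)_{\geq1}$ the spaces $R\Omega^\infty_{S^1}\Sigma^iE$, $i\geq0$, form an object $RE$ of $\Sp(\Sper k)_{\geq1}$. It is the $S^1$-spectrum underlying $E[\rho^{-1}]$.

\begin{proof}[Proof of Theorem \ref{thm:second}]
As a left adjoint, $R\colon\SGc\to\RR$ commutes with suspension. It also commutes with the loop objects and the filtered colimit in \eqref{eq:Q}. So the natural map $\Sigma^\infty RX\to R\Sigma^\infty_{S^1}X$ is an equivalence, and the square commutes.

Let $\mathcal K$ be the fiber product of the other three corners. Its objects are pairs $(E,Y)$ with an equivalence $RE\simeq\Sigma^\infty Y$. For such a pair put
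$$
\Psi(E,Y)=\Omega^\infty_{S^1}E\times_{c\Omega^\infty\Sigma^\infty Y}cY .
$$
The map $Y\to\Omega^\infty\Sigma^\infty Y$ is surjective on the fundamental groups of the stalks. Its fiber is thus connected on $\Sper k$, and hence connected by Lemma \ref{lem:real}. It follows that $\Psi(E,Y)\in\SGc$. Mapping spaces in $\mathcal K$ are fiber products of mapping spaces, so $\Psi$ is right adjoint to the comparison functor $X\mapsto(\Sigma^\infty_{S^1}X,RX)$.

Apply Proposition \ref{prop:unit} to $\Sigma^jX$ and take $j$-fold loops. This shows that $D$ inverts every transition map in \eqref{eq:Q}. Since $D$ preserves filtered colimits, it inverts $X\to\Omega^\infty_{S^1}\Sigma^\infty_{S^1}X$. By Lemma \ref{lem:R} the unit
\begin{equation}\label{eq:fracture}
X\longrightarrow\Psi(\Sigma^\infty_{S^1}X,RX)
\end{equation}
is an equivalence.

It remains to see that $\Psi$ is conservative. We have $R\Psi(E,Y)\simeq Y$ and $D\Psi(E,Y)\simeq D\Omega^\infty_{S^1}E$. Suppose that $\Psi$ inverts a morphism $(e,y)$. Then $y$ is an equivalence, and so is $Re\simeq\Sigma^\infty y$. Thus both $R$ and $D$ invert $\Omega^\infty_{S^1}e$. By (S1) this map is an equivalence, and hence so is $e$.

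Finally, let $X=\lambda(\G^\bullet\wedge A)$. Then $RX\simeq A_r$, since both have the same universal property. The formula for $Q_{\G}A$ is the zeroth level of \eqref{eq:fracture}.
\end{proof}

Combining Theorem \ref{thm:first} with \cite[Theorem 1.5]{GPO} gives the following model for the category studied there.

\begin{cor}
Let $k$ be an infinite non-real perfect field. Sending a special framed motivic $\Gamma$-space $\mathcal X$ to $\Omega^\infty_{S^1}\Sigma\mathcal X_{S^1,\G}$ is an equivalence from the category $\mathbf H^{\mathsf{fr}}_{\Gamma\M}(k)$ of \cite{GPO} to the homotopy category of $\SGc$. \qed
\end{cor}

\section{Further properties of $\G$-loop spaces}\label{sec:further}

In this section $k$ is non-real. For $X\in\M$ let $\widehat X$ be the tower with $\widehat X_{-n}=\Omega^n_{\G}X$ and the evaluation maps as structure maps. A map of towers $E\to\widehat X$ is the same as a map $E_0\to X$.

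\begin{lem}\label{lem:extension}
Let $f\colon E\to B$ be a map of towers whose fiber is a join, and assume that $B$ is levelwise connected. Let $Y\in\M$ be $t$-truncated, and let $\varphi\colon E\to\widehat Y$ be a map of towers. Then for $n=Nt$ the map $\varphi_{-n}\colon E_{-n}\to\Omega^n_{\G}Y$ factors through $f_{-n}$ up to homotopy.
\end{lem}

\begin{proof}
Define towers over $B$ by Ganea's construction:
$$
E^1=E,\qquad F^j=\fib(E^j\to B),\qquad E^{j+1}=E^j/F^j .
$$
By Example \ref{ex:joins} we have $F^{j+1}\simeq F^j*\Omega B$. So every $F^j$ is a join. By Lemma \ref{lem:join}(1), (M3) and induction, it is levelwise $(j-1)$-connected.

Suppose that the adjoint $\G^m\wedge E_{-m}\to Y$ of $\varphi_{-m}$ extends to a map $\psi\colon\G^m\wedge E^j_{-m}\to Y$. This is the case for $j=1$ and $m=0$. The composite
$$
\G^{m+N}\wedge E^j_{-m-N}\longrightarrow\G^m\wedge E^j_{-m}\xrightarrow{\ \psi\ }Y
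$$
extends the adjoint of $\varphi_{-m-N}$. Its restriction to $\G^{m+N}\wedge F^j_{-m-N}$ factors through an $N$-fold structure map of $F^j$, smashed with $\G^m$. So this restriction is null by Proposition \ref{prop:key}(1), and the composite extends over $\G^{m+N}\wedge E^{j+1}_{-m-N}$.

After $t$ steps we obtain a map $E^{t+1}_{-n}\to\Omega^n_{\G}Y$ that extends $\varphi_{-n}$. Its target is $t$-truncated, and $E^{t+1}_{-n}\to B_{-n}$ has $t$-connected fiber and connected base. So it factors through $B_{-n}$.
\end{proof}

\begin{lem}\label{lem:Hspace}
\begin{enumerate}
\item If $X\in\M$ is connected and $t$-truncated, then $\Omega_{\G}^{Nt}X$ is an $H$-space.
\item If $Y\in\M$ is connected and $t$-truncated, and $e\colon\Omega Y\to\Omega Y$ is any pointed map, then $\Omega_{\G}^{Nt}e\simeq\Omega g$ for some self-map $g$ of $\Omega_{\G}^{Nt}Y$.
\end{enumerate}
\end{lem}

\begin{proof}
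We use Example \ref{ex:joins} and Lemma \ref{lem:extension}. For (1), take for $f$ the map $\widehat X\vee\widehat X\to\widehat X\times\widehat X$ and for $\varphi$ the fold map. For (2), take for $f$ the counit $\Sigma\Omega\widehat Y\to\widehat Y$ and for $\varphi$ the adjoint of $\widehat e\colon\Omega\widehat Y\to\Omega\widehat Y$. A factorization $\varphi_{-n}\simeq g\circ f_{-n}$ is adjoint to a homotopy $\Omega^n_{\G}e\simeq\Omega g$.
\end{proof}

Part (1), applied to a classifying space, gives the following.

\begin{cor}
For every strongly $\A^1$-invariant sheaf of groups $\mathbf G$, the contraction $\mathbf G_{-(s+1)}$ is abelian. \qed
\end{cor}

\begin{prop}\label{prop:onestep}
Let $X\in\M$ be connected and $t$-truncated. Then $\Omega_{\G}^{N(2t+1)}X\simeq\Omega V$ for some connected $V\in\M$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:Hspace}(1), $Z=\Omega_{\G}^{Nt}X$ is a connected $H$-space. As in topology, it is a retract of a loop space. Indeed, since $Z$ is connected, left multiplication defines a pointed map $Z\to\Aut(Z)$ to the sheaf of unpointed self-equivalences. The target is a loop object in sheaves, so this map extends over $\Omega\Sigma_{\nis}Z$, where $\Sigma_{\nis}$ is the suspension in sheaves. Evaluation at the base point exhibits $Z$ as a retract of $\Omega\Sigma_{\nis}Z$.

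The sheaf $\Sigma_{\nis}Z$ is simply connected. Applying $L$, then (M3), and then $\tau_{\leq t}$, we obtain maps
$$
Z\xrightarrow{\ i\ }\Omega Y\xrightarrow{\ p\ }Z,\qquad Y=\tau_{\leq t+1}\Sigma Z,\qquad pi\simeq\mathrm{id}.
$$
Put $m=N(t+1)$. By Lemma \ref{lem:Hspace}(2) we have $\Omega_{\G}^m(ip)\simeq\Omega g$ for a self-map $g$ of $\Omega^m_{\G}Y$. Let $V$ be the telescope of $g$, which is connected. Then $\Omega V$ is the telescope of $\Omega_{\G}^m(ip)$. This is also the telescope of $\Omega_{\G}^m(pi)$, namely $\Omega_{\G}^mZ$.
\end{proof}

For the passage to $\PP^1$-spectra we need the following special case of \cite[Theorem 1]{ABH}.

\begin{thm}[Asok--Bachmann--Hopkins]\label{thm:ABH}
Let $k$ have characteristic zero. Let $K=S^d\wedge\G^q\wedge U_+$, where $d\geq q\geq2$ and $U\in\Sm$. Then the fiber of $K\to\Omega_{\PP^1}\Sigma_{\PP^1}K$ is $(d+q-2)$-connected.
\end{thm}

Indeed, their theorem says that this fiber is weakly $S^{d+q-1}\wedge\G^{2q}$-cellular.

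\begin{proof}[Proof of Theorem \ref{thm:third}]
Suppose that $A\simeq\Omega^m_{\G}X$ for some $m$. By (M2) and (M4) we may replace $X$ by the $t$-truncation of the component of its base point. So let $X$ be connected and $t$-truncated.

(1) Put $V_0=X$. Suppose that $V_j$ is connected, with homotopy sheaves in degrees $j+1,\dots,j+t$. Proposition \ref{prop:onestep} gives a connected $V_{j+1}$ with
$$
\Omega V_{j+1}\simeq\Omega_{\G}^{N(2t+2j+1)}V_j .
$$
Its homotopy sheaves lie in degrees $j+2,\dots,j+t+1$. Since $\sum_{j=0}^{t-1}(2t+2j+1)=3t^2$, we obtain $\Omega^n_{\G}X\simeq\Omega^tV_t$.

The sheaf $V_t$ is $t$-connected and $2t$-truncated. The classical Freudenthal theorem, applied to stalks, gives $V_t\simeq\Omega^\infty\tau_{\leq2t}\Sigma^\infty_{\nis}V_t$. Hence $\Omega^n_{\G}X\simeq\Omega^\infty E$ for a sheaf of spectra $E$ with homotopy sheaves in degrees $1,\dots,t$. These are strictly $\A^1$-invariant by (M2), so $E$ is a motivic $S^1$-spectrum.

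(2) The condition is clearly necessary. For the converse put $q=t+1$, and let $E$ be as above. It suffices to show that $\Omega^q_{\G}E$ underlies a $\PP^1$-spectrum. Write $(\Sigma^\infty_{\G},\Omega^\infty_{\G})$ for the adjunction between motivic $S^1$-spectra and $\SH(k)$. Both functors preserve colimits. The functors $\Omega^\infty_{\G}$ and $\Omega_{\G}$ are exact for the homotopy $t$-structures.

Let $K$ be as in Theorem \ref{thm:ABH}. Apply that theorem to all the $\PP^1$-suspensions of $K$, and use (M4). This shows that the fiber of $K\to QK$ is $(d+q-2)$-connected. Letting $d$ grow, we find that the fiber of
$$
C\longrightarrow\Omega^\infty_{\G}\Sigma^\infty_{\G}C
$$
is $t$-connected when $C$ is the $S^1$-suspension spectrum of $S^1\wedge\G^q\wedge U_+$. The same then holds for every $C$ in the subcategory $\mathcal C$ generated under colimits by these spectra.

Let $C\to E$ be the coreflection of $E$ into $\mathcal C$. Mapping the generators of $\mathcal C$ into it shows that $\Omega_{\G}^qC\to\Omega^q_{\G}E$ is an isomorphism on $\pi_i$ for $i\geq1$. Both sides are $1$-connective, so it is an equivalence. Since $E$ is $t$-truncated,
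$$
\Omega^q_{\G}E\simeq\Omega^q_{\G}\tau_{\leq t}C
\simeq\Omega^q_{\G}\tau_{\leq t}\Omega^\infty_{\G}\Sigma^\infty_{\G}C
\simeq\Omega^\infty_{\G}\bigl(\Omega^q_{\G}\tau_{\leq t}\Sigma^\infty_{\G}C\bigr).
$$
Thus $\Omega_{\G}^{n+t+1}X$ is an infinite $\PP^1$-loop space.
\end{proof}

We end with an application in which $\G$-deloopings are available and simplicial ones are not. It is modeled on the telescopic functors of Bousfield and Kuhn \cite{Kuh}. Let $\eta\colon\G\wedge\PP^1\to\PP^1$ be the Hopf map.

\begin{cor}
There is a functor $\Phi\colon\M\to\SH(k)_{\geq1}$ with a natural equivalence
$$
\Phi(\Omega^\infty_{\PP^1}E)\simeq\tau_{\geq1}\bigl((\Omega_{\PP^1}E)[\eta^{-1}]\bigr),\qquad E\in\SH(k).
$$
In particular, the spectrum on the right depends only on the pointed motivic space underlying $E$.
\end{cor}

\begin{proof}
For $A\in\M$, the map $\eta^*\colon\Omega_{\PP^1}A\to\Omega_{\G}\Omega_{\PP^1}A$ makes the constant sequence on $\Omega_{\PP^1}A$ a prespectrum. Apply $\lambda$, pass to the components of the base points, and apply the inverse of \eqref{eq:forget}. This defines $\Phi(A)$.

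Let $A=\Omega^\infty_{\PP^1}E$, and put $E'=\colim_m\Omega^m_{\G}\Omega_{\PP^1}E=(\Omega_{\PP^1}E)[\eta^{-1}]$. Then $\lambda$ of the prespectrum is obtained by applying $\Omega^\infty_{\PP^1}$ to the sequence $E',E',\dots$ with its equivalences $E'\simeq\Omega_{\G}E'$. Since $\Omega_{\G}$ is invertible on $\SH(k)$, that sequence is equivalent to $(\G^n\wedge E')_n$. So we obtain $\Omega^\infty_{S^1}E'$, and the components of its base points form $\Omega^\infty_{S^1}\tau_{\geq1}E'$.
\end{proof}

\end{document}
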